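\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\ALG}{ALG}
\DeclareMathOperator{\Rev}{Rev}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\Lift}{\mathsf{Lift}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bs}{\boldsymbol s}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}

\title{Near-Optimal Matroid Prophet Inequalities\\ from $O(\log\log \mathrm{rank})$ Samples}
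\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider matroid prophet inequalities in which the algorithm sees only samples of the distributions, and the arrival order is chosen by an almighty adversary who knows all values, samples and random bits. With known distributions the optimal competitive ratio is $1/2$. With samples the best established ratio was $1/4-\eps$, and it required at least logarithmically many samples.

We give a $(1/2-\eps)$-competitive algorithm that uses $O_\eps(\log\log\rho)$ samples, where $\rho$ is the rank. It has two parts: (i) a multiplicative price update on a chain of flats, which extends the classical median rule to all matroids, and (ii) a randomized choice of initial prices from which a constant number of updates suffices. We show that rules of this form cannot beat $1/3$ with any fixed number of samples. The same update also gives a $(1/4-\eps)$-selectable matroid online contention resolution scheme from $O_\eps(\log\rho)$ samples, matching the known lower bound.
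\end{abstract}

\section{Introduction}

A prophet inequality compares an online algorithm with a prophet who knows the future. Elements with independent random values are presented one at a time, and each must be accepted or rejected on arrival. An algorithm is \emph{$c$-competitive} if it collects, in expectation, a $c$ fraction of the best feasible value in hindsight. When one element may be accepted, the optimal ratio is $1/2$~\cite{KS77}, and a single threshold at the median of the maximum attains it~\cite{SC84}. Kleinberg and Weinberg~\cite{KW12} proved the same ratio when the accepted set must be independent in a matroid.

These algorithms need the distributions. In the \emph{sample-based} model of Azar, Kleinberg and Weinberg~\cite{AKW14}, the algorithm instead receives a few samples from each of them. For general matroids on $n$ elements, Fu, Lu, Tang, Wu, Wu and Zhang~\cite{FLT24} obtained the ratio $1/4-\eps$ from $O_\eps(\log^4 n)$ samples. Their guarantee holds against the \emph{almighty adversary}, who fixes the order after seeing all values, all samples and all random bits of the algorithm.

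Table~\ref{tab} shows what has been proved since. If the order is fixed in advance, the problem is solved: one sample gives $1/2$~\cite{ABHM26a,ABHHMS26}. Against the almighty adversary, Feldman, Svensson and Zenklusen~\cite{FSZ25} reduced the number of samples for $1/4-\eps$ to roughly logarithmic. An OpenAI preprint~\cite{OAI26} obtains the ratio $2^{-310}$ from one sample, and Abdi, Banihashem, Hajiaghayi and Mittal~\cite{ABHM26b} obtain $1/2$ with known distributions. Two questions remain for this adversary:
\begin{enumerate}
\item \emph{Can a small number of samples give the optimal ratio, rather than half of it?}
\item \emph{Does a good ratio require logarithmically many samples?}
\end{enumerate}

\begin{table}[t]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
Reference & Adversary & Ratio & Samples per element\\
\midrule
\cite{ABHM26a,ABHHMS26} & fixed order & $1/2$ & $1$\\
\cite{ABHM26b} & almighty & $1/2$ & known distributions\\
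\cite{OAI26} & almighty & $2^{-310}$ & $1$\\
\cite{FLT24} & almighty & $1/4-\eps$ & $O_\eps(\log^4 n)$\\
\cite{FSZ25} & almighty & $1/4-\eps$ & $O_\eps(\log n+\log\rho\cdot\log^2\log\rho)$\\
Theorem~\ref{thm:main} & almighty & $1/2-\eps$ & $O_\eps(\log\log\rho)$\\
\bottomrule
\end{tabular}
\caption{Prophet inequalities for general matroids with $n$ elements and rank $\rho$.}
\label{tab}
\end{table}

We answer yes to the first and no to the second. For every matroid of rank $\rho$, we show that $O_\eps(\log\log\rho)$ samples suffice for the ratio $1/2-\eps$ against the almighty adversary (Theorem~\ref{thm:main}). The constant $1/2$ is optimal already in rank one. Earlier techniques meet the following obstacles.
\begin{itemize}
\item The algorithms of~\cite{FLT24,FSZ25} reduce the problem to online contention resolution schemes (OCRSs).
 \begin{itemize}
 \item The best known selectability of a matroid OCRS against this adversary is $1/4$~\cite{FSZ16}.
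 \item Any constant selectability needs $\Omega(\log\rho)$ samples~\cite{FLT22,FLT24}.
 \end{itemize}
\item The algorithm of~\cite{ABHM26b} computes its thresholds from the expected amounts by which values exceed them. A rare and very large value can dominate these expectations without appearing in any sample.
\end{itemize}

Our first contribution is a way of learning prices that estimates no expectation. We keep a chain of flats with one price per layer. For each sample, the elements that the sample would block become slightly more expensive, and all others slightly cheaper. An element whose price does not drift upward is then unblocked at least half of the time, whether or not its large values were ever observed.

Our second contribution is a set of initial prices from which no element is likely to drift upward and only $O_\eps(1)$ updates are needed. It is built by scanning $O_\eps(\log\rho)$ price levels, all with the \emph{same} $O_\eps(\log\log\rho)$ samples. Section~\ref{sec:overview} explains both ideas.

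The update also settles the sample complexity of matroid OCRSs. With $\lceil\eps^{-2}\ln(2\rho)\rceil$ samples it gives selectability $1/4-\eps$ (Theorem~\ref{thm:ocrs}). This removes the factor $\log^2\log\rho$ from the bound of~\cite{FSZ25} and meets the lower bound.

The strongest statement one could hope for is the ratio $1/2$ from a single sample against the almighty adversary. We neither prove nor refute it, and we also leave open whether $O_\eps(1)$ samples give $1/2-\eps$. We do show that either statement would need a different kind of algorithm. For rules that post monotone prices on a chain of flats, as ours and that of~\cite{ABHM26b} do, no fixed number of samples gives a ratio above $1/3$ (Theorem~\ref{thm:lower}).

\subsection{Further Related Works}

Greedy selection within the layers of a chain goes back, in this setting, to the OCRS of~\cite{FSZ16}. Almost non-adaptive rules for known distributions are also studied by Kalantarzadeh and Pashkovich~\cite{KP26}. In rank one, a single sample gives $1/2$ against the almighty adversary~\cite{RWW20}. Dughmi, Livanos and Nuti~\cite{DLN26} study contention resolution from samples for uniform matroids. The matroid secretary conjecture, which motivated much of this area, was proved by Singla~\cite{Sin26}, and Huang~\cite{Hua26} obtained the optimal ratio; those results concern random arrival orders.

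Several of our ingredients have predecessors. The worst-order bound in Lemma~\ref{lem:round} is the argument used in~\cite{ABHM26b}. Our lifting step has the same form as the guard step of~\cite{OAI26}, where it is applied once per weight class; we iterate it and tie it to prices, in the spirit of multiplicative weights~\cite{AHK12}. The closure operation in Section~\ref{sec:start} is a variant of the sample-based selection of protected elements in~\cite{FLT24}. Randomized parameters are used to control adaptivity in~\cite{FLT24,FSZ25}, and our analysis of geometric thresholds follows the sparse vector technique~\cite{DNRRV09}. The use of Ramsey's theorem in Appendix~\ref{app:lower} is in the style of~\cite{ALMM19,CDFS19}.

\section{Preliminaries}

Vectors are written in bold, and $a^+=\max\{a,0\}$.

\paragraph{Matroids.}
Let $\mathcal M=(U,\mathcal I)$ be a known matroid with $n$ elements and rank $\rho\ge1$. Loops can always be rejected, so we assume there are none. We write $\rank(S\mid F)=\rank(S\cup F)-\rank(F)$. A \emph{flat} is a set $F$ with $\Span(F)=F$. The empty set is a flat, and so is any intersection of flats. For $\bv\ge0$, let $\OPT(\bv)$ be the maximum weight of an independent set. The greedy algorithm shows that
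\begin{equation}\label{eq:integral}
\OPT(\bv)=\int_0^\infty \rank(\{e: v_e>z\})\,dz .
\end{equation}

\paragraph{Prophet Inequalities.}
The values $v_e\ge0$ are independent, with arbitrary unknown distributions, and $\mu=\E[\OPT(\bv)]$ is finite. A \emph{sample} is an independent copy of the vector $\bv$. The algorithm receives its samples first. It then sees each element with its value, decides irrevocably whether to accept it, and must keep the accepted set independent. Let $\ALG$ be the \emph{minimum over all arrival orders} of the accepted value, for given values, samples and random bits. The algorithm is $c$-competitive against the almighty adversary if $\E[\ALG]\ge c\mu$ for all distributions.

\paragraph{Online Contention Resolution Schemes.}
Let $\bx$ be an unknown point of the matroid polytope, so that $\bx\ge0$ and $\sum_{e\in S}x_e\le\rank(S)$ for all $S$. Each element $e$ is active independently with probability $x_e$. An OCRS receives independent samples of the active set and then selects online an independent set of active elements. It is \emph{$c$-selectable} against the almighty adversary if each element, conditioned on being active, is with probability at least $c$ accepted under every arrival order.

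\section{Matroid Prophet Inequalities from Samples}

This section proves our main result.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2)$ and every matroid of rank $\rho$, there is a $(\frac12-\eps)$-competitive algorithm against the almighty adversary that uses
\[
O\!\left(\frac{\log(1/\eps)}{\eps^{4}}\cdot\log\frac{\log 2\rho}{\eps}\right)
\]
samples. It runs in time polynomial in $n$ and $1/\eps$, given an independence oracle.
\end{theorem}

\subsection{Overview of Our Techniques}\label{sec:overview}

\paragraph{Toy Example.}
In rank one, keep a single price. Given a sample, multiply the price by $\beta=1+\delta$ if some value exceeds it, and divide it by $\beta$ otherwise. If the price ends near where it began, it has moved up and down about equally often. So at a random time it behaves like the median threshold: a sale happens about half of the time, and about half of the time the slot stays free.

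\paragraph{Our Approach.}
In a general matroid, we keep prices whose upper level sets are flats. Elements of equal price form a layer, and each layer is filled greedily after contracting all more expensive elements. The price of an element rises if the sampled elements that exceed their price span it in its layer, and falls otherwise. This preserves the chain of flats.

Both halves of the rank-one argument survive. The revenue of a round is determined by the change in the maximum total price of a basis, so in the long run it is about half of that total. Each element whose price has no net rise is unblocked in at least half of the rounds, so it keeps about half of its expected surplus.

\paragraph{Main Difficulty.}
The initial prices must be high enough that they do not need to rise, and low enough that they settle quickly. Starting every price at the largest sampled value meets the first demand, but the descent takes about $\log\rho$ rounds. Pricing each element at the level where the samples first span it meets the second, but it overfits. For intuition, take a very long circuit and price each member but one at its largest sample. The cheapest member is the one whose samples were all unusually small. Its true value is likely to exceed its price, and it then blocks the remaining element of the circuit.

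We therefore scan the price levels upward and, at each level, keep the elements that are spanned in many of the samples. The meaning of ``many'' is drawn afresh at each level from a geometric distribution. Each element drops out at most once, and by memorylessness it rarely does so by a narrow margin. The failure probabilities thus do not add up over the levels. The number of levels enters only through the largest geometric variable, which is why its logarithm appears.

\subsection{Chains of Flats and the Lifting Step}

A \emph{height function} is a map $h:U\to\{0,1,2,\dots\}$ such that $F_j=\{e:h(e)\ge j\}$ is a flat for every $j$. Given a set $R$ of active elements, write $R_j=\{e\in R:h(e)=j\}$. We use three operations.
\begin{itemize}
\item An element $e$ of height $j$ is \emph{covered by $R$} if $e\in\Span(F_{j+1}\cup R_j)$.
\item \emph{Layered greedy} accepts an arriving $e\in R$ of height $j$ if and only if $e\notin\Span(F_{j+1}\cup A_j)$, where $A_j$ is the set of previously accepted elements of height $j$.
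\item $\Lift(h,R)$ is obtained from $h$ by adding $1$ to the height of every element covered by $R$.
\end{itemize}
For $\lambda>1$, define the potential
\begin{equation}\label{eq:potential}
\Psi_\lambda(h)=\rho+\sum_{j\ge1}(\lambda^j-\lambda^{j-1})\rank(F_j).
\end{equation}
By \eqref{eq:integral}, this is the maximum weight of an independent set under the weights $\lambda^{h(e)}$.

\begin{lemma}\label{lem:lift}
Let $h$ be a height function, $R\subseteq U$, and $a_j=\rank(R_j\mid F_{j+1})$.
\begin{enumerate}[label=(\alph*)]
\item Under every arrival order, layered greedy returns an independent set with exactly $a_j$ elements of height $j$. This set contains every $e\in R$ that is not covered by $R\setminus\{e\}$.
\item $h'=\Lift(h,R)$ is a height function, and $\Psi_\lambda(h')=\Psi_\lambda(h)+(\lambda-1)\sum_{j\ge0}\lambda^ja_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The final set $A_j$ is a basis of $R_j$ in the contraction by $F_{j+1}$, so it has size $a_j$. All accepted elements of greater height lie in $F_{j+1}$. Downward induction on $j$ therefore shows that the union of the $A_j$ is independent. A rejected $e\in R_j$ lies in the span of $F_{j+1}$ and other elements of $R_j$.

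(b) Since $F_j$ is a flat, $\Span(F_{j+1}\cup R_j)\subseteq F_j$. Hence $\{e:h'(e)\ge j+1\}=\Span(F_{j+1}\cup R_j)$. This is a flat of rank $\rank(F_{j+1})+a_j$. Now apply \eqref{eq:potential}.
\end{proof}

\subsection{Learning Prices from Samples}

Fix $\delta\in(0,1/5]$ and a positive even integer $T$, and let $\beta=1+\delta$. A \emph{start} is a random pair $(\theta,h^0)$ consisting of a number $\theta\ge0$ and a height function $h^0$. From a start, the algorithm proceeds as follows.

\paragraph{Learning Prices.}
Take $T$ samples $\bs^0,\dots,\bs^{T-1}$, independent of the start. For $t=0,1,\dots$, put
\[
\ell^t(e)=2h^t(e)-t,\qquad p^t_e=\theta\beta^{\ell^t(e)},
\]
and, as long as $t<T$,
\[
R^t=\{e:s^t_e>p^t_e\},\qquad h^{t+1}=\Lift(h^t,R^t).
\]
Thus $\ell^t(e)$ moves up by one in round $t$ if $e$ is covered by $R^t$, and down by one otherwise.

\paragraph{Selection Rule.}
Draw $\tau$ uniformly from $\{0,\dots,T-1\}$. Run layered greedy with heights $h^\tau$ on the active set $\{e:v_e>p^\tau_e\}$.

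\medskip
The two demands on the initial prices are made precise by the next definition.

\begin{definition}
Let $\by$ be the coordinatewise maximum of $\bs^0,\dots,\bs^{T-1}$. A start is \emph{$(C,\eta)$-good} if
\begin{enumerate}[label=(G\arabic*)]
\item $\E[\OPT(\bp^0)]\le C\mu$, and
\item for every element $e$, we have $\Pr[e\in P_e]\le\eta$, where
\[
P_e=\Span\big(\{f:h^0(f)>h^0(e)\}\cup\{f:y_f>p^0_e\}\big).
\]
\end{enumerate}
\end{definition}

We prove the following two lemmas in Sections~\ref{sec:dynamics} and~\ref{sec:start}.

\begin{lemma}\label{lem:dynamics}
From a $(C,\eta)$-good start with $C\ge1$,
\[
\E[\ALG]\ge\left(\frac12-\delta-\frac\eta2-\frac{3+\ln C}{\delta T}\right)\mu .
\]
\end{lemma}

\begin{lemma}\label{lem:start}
If $1/\delta$ is an integer, a $(4T/\delta,\,3\delta)$-good start can be computed from $O\big(T\delta^{-2}\log(\delta^{-1}\log2\rho)\big)$ samples.
\end{lemma}

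Here $C$ grows linearly in $T$ but enters Lemma~\ref{lem:dynamics} only through its logarithm. So $T$ can be chosen independently of the matroid.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta=1/\lceil3/\eps\rceil$ and $T=2\lceil10\delta^{-2}\ln(1/\delta)\rceil$, and use the start from Lemma~\ref{lem:start}. Then $T\le21\delta^{-3}$, so $C=4T/\delta\le84\delta^{-4}$ and $3+\ln C\le9\ln(1/\delta)$. By Lemma~\ref{lem:dynamics}, the ratio is at least
\[
\frac12-\delta-\frac{3\delta}2-\frac{9\delta}{20}\ \ge\ \frac12-3\delta\ \ge\ \frac12-\eps .
\]
The number of samples is $T$ plus the number in Lemma~\ref{lem:start}, which gives the stated bound. The price updates, the online decisions and the construction in Section~\ref{sec:start} each use polynomially many comparisons and span computations.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:dynamics}}\label{sec:dynamics}

Let $I^*(\bv)$ be a maximum-weight independent set, with ties broken by a fixed rule. For a number $p\ge0$, define
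\[
u_e(p)=\E\big[(v_e-p)^+\,\ind[e\in I^*(\bv)]\big].
\]
The deterministic functions $u_e$ are nonnegative and nonincreasing, and $\sum_eu_e(0)=\mu$. Since $v_e\le p_e+(v_e-p_e)^+$, every fixed price vector $\bp\ge0$ satisfies
\begin{equation}\label{eq:benchmark}
\mu\le\OPT(\bp)+\sum_eu_e(p_e).
\end{equation}

Let $a^t_j$ be the numbers from Lemma~\ref{lem:lift} for $h^t$ and $R^t$. The \emph{revenue} of round $t$ is $\Rev^t=\sum_j\theta\beta^{2j-t}a^t_j$. Let $D^t_e$ be the indicator that $e$ is not covered by $R^t$, that is, that $\ell^t(e)$ moves down. We first express the value of the algorithm through these quantities.

\begin{lemma}\label{lem:round}
For $0\le t<T$, we have $\E[\ALG\mid\tau=t]\ge\E[\Rev^t]+\sum_e\E[u_e(p^t_e)D^t_e]$.
\end{lemma}

\begin{proof}
Condition on $(\theta,h^t)$, which is independent of both $\bv$ and $\bs^t$. Let $R=\{e:v_e>p^t_e\}$. Split each accepted value into its price and its surplus. By Lemma~\ref{lem:lift}(a), the sum of the accepted prices is the same for all orders. It has the distribution of $\Rev^t$, because $R$ is distributed as $R^t$. By the same lemma, the surplus under any order is at least
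\[
\sum_e(v_e-p^t_e)^+\,\ind\big[e\text{ is not covered by }R\setminus\{e\}\big].
\]
The indicator is independent of $v_e$. It equals $1$ whenever $e$ is not covered by $R$, so its conditional expectation is at least that of $D^t_e$. Finally, the conditional expectation of $(v_e-p^t_e)^+$ is at least $u_e(p^t_e)$.
\end{proof}

Write $\phi_t=\E[\OPT(\bp^t)]$ and $t_0=\lceil\log_\beta C\rceil\le1+2\delta^{-1}\ln C$. If $t_0\ge T$, the bound in Lemma~\ref{lem:dynamics} is nonpositive, so assume $t_0<T$.

\begin{lemma}\label{lem:revenue}
$\displaystyle\sum_{t=0}^{T-1}\E[\Rev^t]\ge\frac1{\beta+1}\sum_{t=t_0}^{T-1}\phi_t-\frac{2\mu}\delta$.
\end{lemma}

\begin{proof}
We have $\OPT(\bp^t)=\theta\beta^{-t}\Psi_{\beta^2}(h^t)$. Lemma~\ref{lem:lift}(b) therefore gives
\begin{equation}\label{eq:recurrence}
\beta\phi_{t+1}=\phi_t+(\beta^2-1)\,\E[\Rev^t].
\end{equation}
The revenue is the total price of an independent set whose sampled values exceed their prices. Hence $\Rev^t\le\OPT(\bs^t)$ and $\E[\Rev^t]\le\mu$. Induction with \eqref{eq:recurrence} and (G1) yields $\phi_t\le(\beta^{-t}C+\beta+1)\mu$. In particular, $\phi_{t_0}\le(\beta+2)\mu$.

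Summing \eqref{eq:recurrence} over $t_0\le t<T$,
\[
(\beta^2-1)\sum_{t=t_0}^{T-1}\E[\Rev^t]=(\beta-1)\sum_{t=t_0}^{T-1}\phi_t+\beta(\phi_T-\phi_{t_0}).
\]
The lemma follows because $\phi_T\ge0$, the earlier revenues are nonnegative, and $\beta(\beta+2)/(\beta^2-1)\le2/\delta$ for $\delta\le1/5$.
\end{proof}

For the surplus we need to know that prices do not drift upward. This is the purpose of (G2).

\begin{lemma}\label{lem:drift}
If $e\notin P_e$, then $\ell^T(e)\le\ell^0(e)$.
\end{lemma}

\begin{proof}
We show by induction on $t\le T$ that every $f$ with $\ell^t(f)\ge\ell^0(e)+2$ lies in the flat $P_e$. For $t=0$, such an $f$ has $h^0(f)>h^0(e)$.

Suppose $\ell^{t+1}(f)\ge\ell^0(e)+2$. If $f$ moved down in round $t$, the induction hypothesis applies to it. Otherwise $\ell^t(f)\ge\ell^0(e)+1$ and $f$ is covered by $R^t$. So $f$ is spanned by elements $g$ of two kinds. Those of greater height have $\ell^t(g)\ge\ell^t(f)+2$ and lie in $P_e$ by induction. The active ones of the same height have $y_g\ge s^t_g>p^t_f\ge p^0_e$ and lie in $P_e$ by definition. Thus $f\in P_e$.

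It follows that $\ell^T(e)\le\ell^0(e)+1$ when $e\notin P_e$. Both $\ell^T(e)$ and $\ell^0(e)$ are even.
\end{proof}

\begin{lemma}\label{lem:surplus}
$\displaystyle\sum_{t=0}^{T-1}\sum_e\E[u_e(p^t_e)D^t_e]\ge\frac12\sum_{t=0}^{T-1}\sum_e\E[u_e(\beta p^t_e)]-\frac{\eta T\mu}2$.
\end{lemma}

\begin{proof}
Fix $e$ and a realization, and consider the walk $\ell^0(e),\dots,\ell^T(e)$. For each integer $\ell$, the steps from $\ell$ to $\ell+1$ alternate with the steps from $\ell+1$ to $\ell$. The former outnumber the latter only if $\ell^0(e)\le\ell<\ell^T(e)$, and then by one. Give both kinds of step the weight $u_e(\theta\beta^{\ell+1})\le u_e(0)$. Summing over $\ell$,
\[
\sum_tu_e(\beta p^t_e)(1-D^t_e)\le\sum_tu_e(p^t_e)D^t_e+u_e(0)\big(\ell^T(e)-\ell^0(e)\big)^+ .
\]
Also $\sum_tu_e(\beta p^t_e)D^t_e\le\sum_tu_e(p^t_e)D^t_e$, as $u_e$ is nonincreasing. Adding the two inequalities,
\[
\sum_tu_e(\beta p^t_e)\le2\sum_tu_e(p^t_e)D^t_e+u_e(0)\big(\ell^T(e)-\ell^0(e)\big)^+ .
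\]
The net rise of the walk is at most $T$. By Lemma~\ref{lem:drift} and (G2), it is positive with probability at most $\eta$. Take expectations, sum over $e$, and use $\sum_eu_e(0)=\mu$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dynamics}]
Apply \eqref{eq:benchmark} to each realization of $\beta\bp^t$. This gives $\mu\le\beta\phi_t+\sum_e\E[u_e(\beta p^t_e)]$, and hence
\[
\frac{\phi_t}{\beta+1}+\frac12\sum_e\E[u_e(\beta p^t_e)]\ge\frac{\mu}{\beta(\beta+1)}\ge\Big(\frac12-\delta\Big)\mu .
\]
Combine Lemmas~\ref{lem:round}, \ref{lem:revenue} and~\ref{lem:surplus}, and discard the nonnegative terms with $t<t_0$ on the right side of Lemma~\ref{lem:surplus}. We obtain
\[
T\cdot\E[\ALG]\ge(T-t_0)\Big(\frac12-\delta\Big)\mu-\frac{2\mu}\delta-\frac{\eta T\mu}2 .
\]
Since $t_0/2+2/\delta\le(3+\ln C)/\delta$, the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:start}}\label{sec:start}

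Let $S_1,\dots,S_k\subseteq U$ and let $m\ge1$ be an integer. Call a set $F$ \emph{$m$-closed} if every $e\notin F$ lies in $\Span(F\cup S_i)$ for fewer than $m$ indices $i$. Starting from $F=\emptyset$, keep adding an element that violates this condition until none is left. Denote the result by $\Cl_m(S_1,\dots,S_k)$.

\begin{lemma}\label{lem:closure}
Write $\Cl_m=\Cl_m(S_1,\dots,S_k)$ and $\Cl^+_m=\Cl_m(S_1,\dots,S_k,S_{k+1})$.
\begin{enumerate}[label=(\alph*)]
\item $\Cl_m$ is the smallest $m$-closed set. It is a flat, it is symmetric in $S_1,\dots,S_k$, and $\Cl_{m+1}\subseteq\Cl_m$.
\item $\Cl^+_{m+1}\subseteq\Cl_m\subseteq\Cl^+_m$.
\item $m\cdot\rank(\Cl_m)\le\sum_{i=1}^k\rank(S_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If the current set lies inside an $m$-closed set, then so does the element added next, by monotonicity of the span. So $\Cl_m$ is the smallest $m$-closed set, which implies symmetry and monotonicity in $m$. If $m>k$, it is empty. If $m\le k$, every $m$-closed set $F$ is a flat, since an element of $\Span(F)$ lies in all $k$ spans.

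(b) A set that is $m$-closed for the first $k$ sets is $(m+1)$-closed for all $k+1$. A set that is $m$-closed for all $k+1$ sets is $m$-closed for the first $k$.

(c) Consider a step that adds $e$ and increases $\rank(F)$. It lowers $\rank(S_i\mid F)$ by one for each of the at least $m$ indices with $e\in\Span(F\cup S_i)$. No step increases any of these conditional ranks. Their sum begins at $\sum_i\rank(S_i)$ and stays nonnegative.
\end{proof}

\paragraph{Our Construction.}
Set
\[
L=\lceil\log_{\beta^2}(2\rho)\rceil,\qquad m=\lceil(1+\ln L)/\delta\rceil,\qquad k=2m/\delta .
\]
A \emph{batch} is the coordinatewise maximum of $T$ fresh samples. The expected optimum of a batch is at most $T\mu$.
\begin{enumerate}
\item Take $1/\delta$ batches and let $V$ be their largest entry. Put $\theta=V\beta^{-2L}$ and $\theta_j=\theta\beta^{2j}$. Thus $\theta_L=V$ and $\rho\theta\le V$.
\item Take $k$ more batches $\by^1,\dots,\by^k$, and put $S^j_i=\{f:y^i_f>\theta_j\}$.
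\item For $0\le j<L$, draw $G_j$ independently with $\Pr[G_j=g]=\delta(1-\delta)^g$ for $g=0,1,\dots$. Put
\[
m_j=m+G_j,\qquad K_j=\Cl_{m_j}(S^j_1,\dots,S^j_k).
\]
\item Let $h^0(e)$ be the least $j<L$ with $e\notin K_j$, or $L$ if there is none.
\end{enumerate}
For $1\le j\le L$, the set $F_j=\{e:h^0(e)\ge j\}$ equals $K_0\cap\dots\cap K_{j-1}$, and $F_{L+1}=\emptyset$. So $h^0$ is a height function, and $p^0_e=\theta_{h^0(e)}$. The construction uses $(k+1/\delta)T$ samples, which is within the claimed bound because $L=O(\delta^{-1}\log2\rho)$.

\paragraph{Property (G1).}
Use $F_{j+1}\subseteq K_j$, $m_j\ge m$ and Lemma~\ref{lem:closure}(c) to get
\[
\OPT(\bp^0)=\rho\theta+\sum_{j=0}^{L-1}(\theta_{j+1}-\theta_j)\rank(F_{j+1})
\le V+\frac1m\sum_{i=1}^k\sum_{j=0}^{L-1}(\theta_{j+1}-\theta_j)\rank(S^j_i).
\]
With $\theta_{-1}=\theta\beta^{-2}$, we have $\theta_{j+1}-\theta_j=\beta^2(\theta_j-\theta_{j-1})$. Moreover, $S^j_i\subseteq\{f:y^i_f>z\}$ for all $z\le\theta_j$. By \eqref{eq:integral}, the inner sum is therefore at most $\beta^2\OPT(\by^i)$. As there are no loops, $\E[V]\le T\mu/\delta$. Hence
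\[
\E[\OPT(\bp^0)]\le\frac{(1+2\beta^2)\,T\mu}{\delta}\le\frac{4T\mu}\delta .
\]

\paragraph{Property (G2).}
Fix $e$. The vector $\by$ in (G2) is one more independent batch; call it $\by^{k+1}$ and define $S^j_{k+1}$ accordingly. Let $K^+_j$ and $h^+$ be the outcome of steps 3 and 4 when all $k+1$ batches are used, with the same $V$ and the same $m_j$. We bound three events by $\delta$ each.

\emph{The extra batch exceeds $V$.} Among $1/\delta+1$ independent batches, a given one has the strictly largest maximum with probability at most $\delta$. So $\Pr[\max_fy_f>V]\le\delta$.

\emph{The extra batch changes the height of $e$.} Condition on $V$ and on all the batches. Let $n_j$ be the largest $m'\ge1$ with $e\in\Cl_{m'}(S^j_1,\dots,S^j_k)$, or $0$ if there is none. Then $e\notin K_j$ if and only if $m_j>n_j$. By Lemma~\ref{lem:closure}(b), $e\in K_j$ implies $e\in K^+_j$, and $m_j\ge n_j+2$ implies $e\notin K^+_j$. So $h^+(e)\ne h^0(e)$ can only happen if $h^0(e)=j<L$ and $m_j=n_j+1$. The event $h^0(e)=j$ says that $m_i\le n_i$ for all $i<j$ and that $m_j>n_j$. By independence and memorylessness, the probability that $m_j=n_j+1$ given this event is either $0$ or $\delta$. These events are disjoint for different $j$, so
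\[
\Pr[h^+(e)\ne h^0(e)]\le\delta .
\]

\emph{The extra batch is one of the few that span $e$.} For $1\le i\le k+1$, let $\mathcal B_i$ be the event that $j=h^+(e)$ satisfies $j<L$ and $e\in\Span(K^+_j\cup S^j_i)$. For this $j$, the set $K^+_j$ is $m_j$-closed and does not contain $e$. So fewer than $\max_jm_j$ of the events $\mathcal B_i$ occur. The $k+1$ batches are i.i.d.\ and independent of $V$ and the $m_j$, and the sets $K^+_j$ are symmetric in them. Hence all $\mathcal B_i$ have the same probability. Each $G_j$ is stochastically dominated by an exponential variable of mean $1/\delta$, so $\E[\max_jG_j]\le(1+\ln L)/\delta\le m$. Therefore
\[
\Pr[\mathcal B_{k+1}]\le\frac{\E[\max_jm_j]}{k+1}\le\frac{2m}{k+1}\le\delta .
\]

Suppose that none of the three events occurs, and let $j=h^0(e)=h^+(e)$. If $j=L$, then $P_e$ is empty. If $j<L$, then $F_{j+1}\subseteq K_j\subseteq K^+_j$, so
\[
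P_e=\Span(F_{j+1}\cup S^j_{k+1})\subseteq\Span(K^+_j\cup S^j_{k+1}),
\]
and the last set does not contain $e$. Thus $\Pr[e\in P_e]\le3\delta$, which proves Lemma~\ref{lem:start}.\qed

\section{Matroid OCRS from Samples}

Constant selectability requires $\Omega(\log n)$ samples on some graphic matroids~\cite[Appendix C]{FLT24}, and hence $\Omega(\log\rho)$ samples. The lifting step, run without prices, matches this bound.

\begin{theorem}\label{thm:ocrs}
For every $\eps\in(0,1/4)$ and every matroid of rank $\rho$, there is a $(\frac14-\eps)$-selectable OCRS against the almighty adversary that uses $T=\lceil\eps^{-2}\ln(2\rho)\rceil$ samples.
\end{theorem}

\begin{proof}
Thin each sample by keeping every element independently with probability $1/2$, and call the results $R^0,\dots,R^{T-1}$. Let $h^0\equiv0$ and $h^{t+1}=\Lift(h^t,R^t)$. Draw $\tau$ uniformly from $\{0,\dots,T-1\}$. Thin the true active set in the same way, obtaining $R$, and run layered greedy on $R$ with heights $h^\tau$.

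Fix $e$. By Lemma~\ref{lem:lift}(a), $e$ is accepted under every order if it belongs to $R$ and is not covered by $R\setminus\{e\}$. These two events are independent. Given $\tau$ and $h^\tau$, the sets $R$ and $R^\tau$ have the same distribution. The number of rounds in which $e$ is covered is exactly $h^T(e)$. So the selectability of $e$ is at least
\[
\frac12\left(1-\frac{\E[h^T(e)]}T\right).
\]

Let $\lambda=1+\eps$. Since $\bx$ lies in the matroid polytope, \eqref{eq:potential} gives $\sum_fx_f\lambda^{h(f)}\le\Psi_\lambda(h)$ for every height function $h$. Lemma~\ref{lem:lift}(b) and the bound $a_j\le|R_j|$ then yield
\[
\E[\Psi_\lambda(h^{t+1})\mid h^t]\le\Psi_\lambda(h^t)+\eps\sum_f\frac{x_f}2\lambda^{h^t(f)}\le\Big(1+\frac\eps2\Big)\Psi_\lambda(h^t).
\]
We have $\Psi_\lambda(h^0)=\rho$ and $\lambda^{h^T(e)}\le\Psi_\lambda(h^T)$. By Jensen's inequality, $\E[h^T(e)]\ln\lambda\le\ln\rho+\eps T/2$. As $\ln\lambda\ge\eps/(1+\eps)$,
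\[
\frac{\E[h^T(e)]}T\le(1+\eps)\Big(\frac12+\eps\Big)\le\frac12+2\eps .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABHHMS26} H.~Abdi, K.~Banihashem, M.~Hajiaghayi, Z.~Huang, D.~Mittal, and S.~Singla. As easy as rank one: Optimal algorithms for matroid secretary and single-sample matroid prophet. arXiv:2611.08869, 2026.

\bibitem{ABHM26a} H.~Abdi, K.~Banihashem, M.~Hajiaghayi, and D.~Mittal. On the strong matroid secretary conjecture and beyond. arXiv:2609.19118, 2026.

\bibitem{ABHM26b} H.~Abdi, K.~Banihashem, M.~Hajiaghayi, and D.~Mittal. Optimal matroid prophets against almighty adversaries and delegation. arXiv:2611.30933, 2026.

\bibitem{ALMM19} N.~Alon, R.~Livni, M.~Malliaris, and S.~Moran. Private PAC learning implies finite Littlestone dimension. In \emph{STOC}, 2019.

\bibitem{AHK12} S.~Arora, E.~Hazan, and S.~Kale. The multiplicative weights update method: A meta-algorithm and applications. \emph{Theory of Computing}, 8:121--164, 2012.

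\bibitem{AKW14} P.~Azar, R.~Kleinberg, and S.~M. Weinberg. Prophet inequalities with limited information. In \emph{SODA}, 2014.

\bibitem{CDFS19} J.~Correa, P.~D\"utting, F.~Fischer, and K.~Schewior. Prophet inequalities for i.i.d.\ random variables from an unknown distribution. In \emph{EC}, 2019.

\bibitem{DLN26} S.~Dughmi, V.~Livanos, and P.~Nuti. Optimal contention resolution from samples. arXiv:2611.08673, 2026.

\bibitem{DNRRV09} C.~Dwork, M.~Naor, O.~Reingold, G.~Rothblum, and S.~Vadhan. On the complexity of differentially private data release: Efficient algorithms and hardness results. In \emph{STOC}, 2009.

\bibitem{FSZ16} M.~Feldman, O.~Svensson, and R.~Zenklusen. Online contention resolution schemes. In \emph{SODA}, 2016.

\bibitem{FSZ25} M.~Feldman, O.~Svensson, and R.~Zenklusen. Nearly tight sample complexity for matroid online contention resolution. arXiv:2507.09507, 2025.

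\bibitem{FLT22} H.~Fu, P.~Lu, Z.~G. Tang, A.~Turkieltaub, H.~Wu, J.~Wu, and Q.~Zhang. Oblivious online contention resolution schemes. In \emph{SOSA}, 2022.

\bibitem{FLT24} H.~Fu, P.~Lu, Z.~G. Tang, H.~Wu, J.~Wu, and Q.~Zhang. Sample-based matroid prophet inequalities. In \emph{EC}, 2024. arXiv:2406.12799.

\bibitem{Hua26} Z.~Huang. Settling the matroid secretary problem. arXiv:2609.30421, 2026.

\bibitem{KP26} S.~Kalantarzadeh and K.~Pashkovich. Simple and almost non-adaptive $\frac12$-approximation for matroid prophet inequalities. arXiv:2607.20269, 2026.

\bibitem{KW12} R.~Kleinberg and S.~M. Weinberg. Matroid prophet inequalities. In \emph{STOC}, 2012.

\bibitem{KS77} U.~Krengel and L.~Sucheston. Semiamarts and finite values. \emph{Bulletin of the AMS}, 83:745--747, 1977.

\bibitem{OAI26} OpenAI. One sample suffices for matroid prophet inequalities against an almighty adversary. Preprint, \url{github.com/openai/math}, September 2026.

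\bibitem{RWW20} A.~Rubinstein, J.~Z. Wang, and S.~M. Weinberg. Optimal single-choice prophet inequalities from samples. In \emph{ITCS}, 2020.

\bibitem{SC84} E.~Samuel-Cahn. Comparison of threshold stop rules and maximum for independent nonnegative random variables. \emph{Annals of Probability}, 12:1213--1216, 1984.

\bibitem{Sin26} S.~Singla. The matroid secretary conjecture is true. arXiv:2609.14555, 2026.

\end{thebibliography}

\appendix

\section{Non-existence of Near-Optimal Chain-Price Rules with $O(1)$ Samples}\label{app:lower}

A \emph{chain-price rule} uses its samples and random bits to choose a height function $h$ and prices $p_e\in\mathbb R\cup\{\infty\}$ that are a nondecreasing function of $h(e)$. It then runs layered greedy on $\{e:v_e>p_e\}$. The algorithm of Theorem~\ref{thm:main} has this form. So does that of~\cite{ABHM26b}, except that it uses weak inequalities. That makes no difference below, since slightly lowering the prices has the same effect on finitely many possible values.

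\begin{theorem}\label{thm:lower}
For every $k\ge1$ and $\eps>0$, there is a matroid on which no chain-price rule with $k$ samples is $(\frac13+\eps)$-competitive, even for one fixed arrival order.
\end{theorem}

The theorem concerns this format only; for a fixed order, other algorithms reach $1/2$ from one sample~\cite{ABHM26a}. The proof makes the long circuit of Section~\ref{sec:overview} precise. A $c$-competitive rule must post low prices with probability about $2c$. When it does, it almost always blocks a certain hidden element, which it can afford only with probability $1-c$.

\paragraph{Parameters.}
Fix an integer $N\ge2$ with $4/N<\eps$, and let $\gamma=1/N$, $B=kN$ and $K=k(k+1)+1$. By Ramsey's theorem, we can choose $L$ so that the following holds. Whenever the $(K+1)$-subsets of a set of size at least $\gamma L$ are colored with $((K+1)N+1)^{K+1}$ colors, some subset of size $2NK+2$ has all its $(K+1)$-subsets of one color. Let $A=2LN^2$ and $r=A^K$, and let $q>N$ be prime. Define
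\[
\alpha_\ell=wB^{-\ell}\quad(\ell\in[L]),\qquad \alpha=\gamma wB^{-L-1}\Big/\tbinom LK,
\]
where $w>0$ is chosen so that $\sum_\ell\alpha_\ell+\binom LK\alpha=1$. Finally, take an integer $\rho\ge r/\alpha$.

\paragraph{The Instance.}
The matroid is represented over $\mathbb F_q^\rho$. For each \emph{axis} $i\in[\rho]$, it has two elements $a_i,a_i'$, both represented by the $i$-th unit vector. It also has an element $z_{\bu}$ for each nonzero vector $\bu$. All $a_i$ arrive first, then all $a'_i$, then all $z_{\bu}$. Parallel elements have equal heights, so each axis has one price $p_i$.

The elements $z_{\bu}$ have value $0$. Each axis independently receives a type, hidden from the rule, that determines its distributions.
\begin{itemize}
\item Type $\ell\in[L]$ has probability $\alpha_\ell$. The value of $a_i$ is $B^\ell$. The value of $a'_i$ is $B^{\ell+1}$ with probability $1/B$, and $0$ otherwise.
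\item Type $S$, for each $K$-subset $S\subseteq[L]$, has probability $\alpha$. The value of $a'_i$ is $0$. For each $\ell\in[L]$, the value of $a_i$ is $B^\ell$ with probability $A^{-(k+1)-|\{x\in S:x>\ell\}|}$. Otherwise it is $B^{L+1}$.
\end{itemize}
The \emph{pattern} of an axis is the list of its $k$ samples. Let $\sigma_\ell$ be the pattern in which $a_i$ always has value $B^\ell$ and $a'_i$ always has value $0$. Fix a chain-price rule that is $c$-competitive for all distributions, where $c\le1$. We will show that $c\le1/3+4\gamma$.

\paragraph{Step 1: Prices Are Often Low.}
Let $\mathcal G_\ell$ be the event that at least $\gamma\rho\alpha_\ell$ axes have pattern $\sigma_\ell$ and price below $B^{\ell+1}$. Call $\ell$ \emph{good} if $\Pr[\mathcal G_\ell]\ge2c-6\gamma$. We claim that at least $\gamma L$ levels are good.

The prophet earns at least $(2-\gamma)B^\ell$ in expectation from an axis of type $\ell$. The rule earns at most $B^\ell\,\ind[p_i<B^{\ell+1}]$ in expectation, given the types and prices. Indeed, if $p_i<B^\ell$ then $a_i$ is active and $a'_i$ is never accepted, and otherwise only $a'_i$ can be accepted. The axes of the types $S$ contribute at most $\gamma\rho w$ in expectation. Let $X_\ell$ count the axes of type $\ell$ priced below $B^{\ell+1}$. Averaging the guarantee over the types gives
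\[
\frac1L\sum_\ell\frac{\E[X_\ell]}{\rho\alpha_\ell}\ge c(2-\gamma)-\frac\gamma L\ge2c-2\gamma .
\]
The number of axes of type $\ell$ has mean $\rho\alpha_\ell\ge N^2$, so its standard deviation is at most $\gamma\rho\alpha_\ell$. Each such axis has a pattern other than $\sigma_\ell$ with probability at most $k/B=\gamma$. Splitting according to $\mathcal G_\ell$, we get $\E[X_\ell]\le\rho\alpha_\ell(\Pr[\mathcal G_\ell]+3\gamma)$. So the average of $\Pr[\mathcal G_\ell]$ is at least $2c-5\gamma$, and the claim follows.

\paragraph{Step 2: A Hidden Element.}
Fix the types and a nonzero $\bu$. Then $z_{\bu}$ is covered by the active elements $a_i$ with probability at most $1-c$. To see this, give $z_{\bu}$ the value $\xi^{-2}$ with probability $\xi$. The prophet earns at least $1/\xi$. The samples reveal the change with probability at most $k\xi$, and a covered $z_{\bu}$ is rejected. Hence
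\[
c/\xi\le\rho B^{L+1}+\big(\Pr[z_{\bu}\text{ is not covered}]+k\xi\big)/\xi,
\]
where the probability refers to the unchanged instance. Let $\xi\to0$.

Given a $K$-subset $S$, we choose $\bu$ as follows. Put each axis of type $S$ into a set $I$ independently with probability $r/(\rho\alpha)$, so that $\E|I|=r$. Let $u_i$ be independent and uniform in $\mathbb F_q\setminus\{0\}$ for $i\in I$, and $0$ otherwise. By the previous paragraph,
\begin{equation}\label{eq:hidden}
\Pr[I\ne\emptyset\text{ and }z_{\bu}\text{ is covered by the active }a_i]\le1-c .
\end{equation}

Let $P(\sigma)$ be the overall probability of a pattern $\sigma$, and $P_S(\sigma)$ its probability under type $S$. Condition on the samples and random bits of the rule. The events $i\in I$ are then independent, and an axis $i$ with pattern $\sigma$ belongs to $I$ with probability
\[
\omega^S_i=\frac r\rho\cdot\frac{P_S(\sigma)}{P(\sigma)} .
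\]
Given $i\in I$, the true value of $a_i$ is a fresh draw from type $S$. Define
\[
\nu_S(p)=\sum_{i:\,p_i\le p}\omega^S_i,\qquad g(S)=\min\{p\in\mathbb R:\nu_S(p)\ge N\},
\]
with $g(S)=\infty$ if there is no such $p$. Say that $S$ \emph{jumps} if $g(S)<\infty$ and $\nu_S(g(S))\ge NA^k$. Two facts about $g$ are needed.
\begin{enumerate}[label=(\roman*)]
\item \emph{If $\ell\ge\max S$ and $\mathcal G_\ell$ holds, then $g(S)<B^{\ell+1}$.} We have $P_S(\sigma_\ell)=A^{-k(k+1)}$ and $P(\sigma_\ell)\le2\alpha_\ell$. So the axes counted by $\mathcal G_\ell$ have total weight $\omega^S$ at least $\gamma A/2\ge N$.
\item \emph{Suppose that, for every $\ell$, the numbers of elements of $S$ and of $S'$ above $\ell$ differ by at most one. If both sets jump, then $g(S)=g(S')$.} The probability of any single value differs between the two types by a factor of at most $A$. So $\nu_{S'}\ge A^{-k}\nu_S$. If $S$ jumps, this gives $g(S')\le g(S)$. The reverse inequality is symmetric.
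\end{enumerate}

\paragraph{Step 3: Choosing $S$.}
Color each $(K+1)$-set $Y$ of good levels by the numbers
\[
\big\lfloor(K+1)N\cdot\Pr[g(Y\setminus\{x\})<B^x]\big\rfloor\qquad(x\in Y),
\]
listed in increasing order of $x$. Let $x_0<x_1<\dots<x_{2NK+1}$ be good levels all of whose $(K+1)$-subsets have the same color. Let $S$ consist of $K$ of these levels, and let $x<x'$ be two others with no element of $S$ between them. Comparing the colors of $S\cup\{x\}$ and $S\cup\{x'\}$ gives
\begin{equation}\label{eq:gap}
\Pr[B^x\le g(S)<B^{x'}]\le\frac\gamma{K+1}.
\end{equation}

For $d\in[N]$, let $S_d=\{x_{2j-1}:j\in[NK],\ j\equiv d\pmod N\}$. Any two of these sets satisfy the hypothesis of (ii). Let $Z_d$ be the union of the intervals $[B^{x_{2j-2}},B^{x_{2j}})$ over the same indices $j$. The sets $Z_d$ are pairwise disjoint. By (ii), the $N$ events ``$S_d$ jumps and $g(S_d)\in Z_d$'' are therefore disjoint. Fix $d$ for which this event has probability at most $\gamma$, and put $S=S_d$.

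The set $[B^{x_0},B^{x_{2NK+1}})\setminus Z_d$ is a union of at most $K+1$ intervals to which \eqref{eq:gap} applies. So it contains $g(S)$ with probability at most $\gamma$. By (i) with the good level $\ell=x_{2NK}$, we have $g(S)<B^{x_{2NK+1}}$ with probability at least $2c-6\gamma$. Hence the following event $\mathcal E$ has probability at least $2c-8\gamma$:
\[
g(S)<B^{L+1},\quad\text{and either }g(S)<B^{\min S}\text{ or }S\text{ does not jump.}
\]

\paragraph{Step 4: The Hidden Element Is Covered.}
Each of the following four events has probability at most $\gamma$.
\begin{enumerate}
\item $g(S)<\infty$, and no axis of $I$ has price at most $g(S)$. The probability is at most $e^{-N}$.
\item $I\ne\emptyset$ and $h(z_{\bu})>j$, where $j=\min_{i\in I}h(a_i)$. Some unit vector indexed by $I$ lies outside the subspace spanned by $F_{j+1}$. Given the other coefficients, at most one value of its coefficient puts $\bu$ in that subspace. So the probability is at most $1/(q-1)$.
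\item $g(S)<\infty$, $S$ does not jump, and some $i\in I$ with $p_i\le g(S)$ has $v_{a_i}<B^{L+1}$. The probability is at most $NA^k\cdot LA^{-k-1}$.
\item Some $i\in I$ has $v_{a_i}<B^{\min S}$. The probability is at most $r\cdot LA^{-k-1-K}$.
\end{enumerate}
Suppose that $\mathcal E$ holds and none of these events does. Prices are nondecreasing in height, so the axes of $I$ with the least height $j$ have price at most $g(S)$. Their elements $a_i$ are therefore all active. Together with $F_{j+1}$ they span $z_{\bu}$, which has height $j$. So $z_{\bu}$ is covered with probability at least $2c-12\gamma$. By \eqref{eq:hidden}, $2c-12\gamma\le1-c$, that is, $c\le1/3+4\gamma<1/3+\eps$. This proves Theorem~\ref{thm:lower}.\qed

\end{document}
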